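# The disc law and modified scattering for the planar Vlasov–Poisson and Schrödinger–Poisson systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of the repulsive Vlasov–Poisson system in $\mathbb R^2$, for small data without symmetry and for radial data of any size with nonvanishing angular momentum. The charge spreads uniformly over a disc of radius $t\sqrt{(M/\pi)\log t}$, where $M$ is the total charge. The density satisfies $t^2\log t\,\|\rho(t)\|_\infty\to1$, and the distribution function scatters along modified trajectories. The radial case answers two open questions of Ben-Artzi, Morisse and Pankavich. We prove the same disc law, with modified scattering, for small solutions of the planar Schrödinger–Poisson system.

## 1. Introduction

Given a density $\rho\ge0$ on $\mathbb R^2$, put
$$\phi=\tfrac1{2\pi}\log|\cdot|*\rho,\qquad E=\nabla\phi=K*\rho,\qquad K(x)=\frac{x}{2\pi|x|^2}.$$
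We study the repulsive systems
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad \rho=\int f\,dv,\tag{VP}$$
$$i\partial_t\psi+\tfrac12\Delta\psi+\phi\psi=0,\qquad\rho=|\psi|^2.\tag{SP}$$
The data $f_0\ge0$ and $\psi_0$ are prescribed at $t=1$. We assume $M=\int\rho>0$, and write $B$ for the disc of area $M$ centered at the origin.

### Previous results

In three dimensions, small solutions decay at the linear rate and undergo modified scattering [BD, CK, IPWW, HN]. Huang, Pausader and Suzuki [HPS] extended the kinetic result to convex domains with a conducting wall. Huang and Xie [HX] recently reached the potentials $|x|^{-\alpha}$, $0<\alpha\le1/2$, in $\mathbb R^3$. In all these cases the force is integrable in time. In the plane it is not, and velocities are unbounded however small the data are.

Global existence in the plane is due to Ukai and Okabe [UO] for (VP) and to Masaki [M] for (SP). Dolbeault and Rein [DR] obtained integral dispersion estimates, including logarithmic growth of the kinetic energy.

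The best pointwise results I know are those of Ben-Artzi, Morisse and Pankavich [BMP]. For radial solutions of (VP) with angular momentum bounded away from zero, they proved
$$\frac1{t^2\log t}\lesssim\|\rho(t)\|_\infty\lesssim\frac1t,\qquad \frac1{t\sqrt{\log t}}\lesssim\|E(t)\|_\infty\lesssim\frac1t.$$
They also proved $t\lesssim|x(t)|\lesssim t\sqrt{\log t}$ for characteristics starting in $\{f_0>0\}$, the upper rate being that of the support. They posed two open problems:

1. Does every such characteristic escape at the faster rate?
2. Does $f$ converge in some modified sense?

I know of no earlier sharp pointwise decay or scattering theorem for (VP) or (SP), even for small data.

### New results

Below, $\varepsilon>0$ is a small absolute constant.

**Theorem 1.** *Let $f$ solve (VP), and assume one of the following.*

- **(S)** *$f_0\in C_c^\infty(\mathbb R^4)$, and the functions $g_z(y)=f_0(y,y+z)$ satisfy*
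$$\int(1+|z|)\big(\|g_z\|_{L^1}+\|g_z\|_{H^4}\big)\,dz\le\varepsilon.$$
- **(R)** *$f_0\in C^1_c(\mathbb R^4)$ is invariant under simultaneous rotations of $x$ and $v$, and $x\wedge v\ne0$ on $\operatorname{supp}f_0$. There is no size restriction.*

*Then the following hold as $t\to\infty$.*

**(a) Disc law.** *The rescaled density $\nu_t(\xi)=t^2\log t\;\rho(t,t\sqrt{\log t}\,\xi)$ satisfies*
$$\|\nu_t\|_\infty\le1+C(\log t)^{-1/3},\qquad\|\nu_t-\mathbf 1_B\|_{L^1}\le C(\log t)^{-1/6}.$$
*Moreover,*
$$t^2\log t\,\|\rho(t)\|_\infty\to1,\qquad t\sqrt{\log t}\,\|E(t)\|_\infty\to\sqrt{M/(4\pi)}.$$

**(b) Particles.** *Along every characteristic, $x(t)/(t\sqrt{\log t})$ and $v(t)/\sqrt{\log t}$ have a common limit $\Omega\in\overline B$. The limit depends continuously on the initial point, and it pushes $f_0\,dx\,dv$ forward to Lebesgue measure on $B$. In case (R), $\Omega\neq0$ at every point where $f_0>0$.*

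**(c) Modified scattering.** *There is $t_1\ge1$, equal to $1$ in case (S), such that the solutions of*
$$\partial_t^2X=E(t,X),\qquad X(t_1,y)=t_1y,\qquad\partial_tX(t_1,y)=y\tag{1}$$
*define diffeomorphisms $X(t,\cdot)$ of $\mathbb R^2$ for all $t\ge t_1$. There is $f_\infty\in C_c(\mathbb R^4)$ with*
$$\sup_{y,\zeta}\Big|f\big(t,X,\partial_tX+(D_yX)^{-T}\zeta\big)-f_\infty(y,\zeta)\Big|\le Ct^{-1/2}.$$
*With $n_\infty=\int f_\infty\,d\zeta$, we have, uniformly in $x$,*
$$E(t,x)=\int K(x-X(t,y))\,n_\infty(y)\,dy+O(t^{-3/2}).\tag{2}$$

Hypothesis (R) is that of [BMP]. Theorem 1 closes both gaps in their bounds and answers both questions affirmatively.

**Theorem 2.** *Let $\psi_0$ be a Schwartz function with $\|e^{-i|x|^2/2}\psi_0\|_{H^4}\le\varepsilon$. Then the solution of (SP) satisfies (a). In particular,*
$$t\sqrt{\log t}\,\|\psi(t)\|_\infty\to1.$$
*The maps (1), with $t_1=1$, are diffeomorphisms. Define $\Theta$ by*
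$$\Theta(t,X(t,y))=\tfrac12|y|^2+\int_1^t\Big(\tfrac12|\partial_tX(t',y)|^2+\phi(t',X(t',y))\Big)dt'.$$
*There is $\psi_\infty\in L^2\cap L^\infty$ such that*
$$\big\|(\det D_yX)^{1/2}\,(e^{-i\Theta}\psi)(t,X)-\psi_\infty\big\|_{L^2_y\cap L_y^\infty}\le Ct^{-1/2},$$
*and (2) holds with $n_\infty=|\psi_\infty|^2$.*

The flow $X$ is not explicit. By (2), it solves the Lagrangian pressureless Euler–Poisson equation with charge $n_\infty$, up to an error $O(t^{-3/2})$. The error exponents are not optimized, and large data without symmetry are not treated.

### Method and credit

Our rescaling and field estimates resemble those of [HPS], which builds on [IPWW]. There one blows space down by the factor $t$ and replaces the true field by the Green-function field of the blown-down charge, gaining a power of $t$. The field gradient is estimated one scale at a time, subtracting a constant from the density on the small scales.

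In [HPS] the blown-down charge comes to rest. In the plane it keeps moving, as a damped cold fluid in the time $s=\log t$. The scale-by-scale estimate then feeds back into itself, and its numerical constant decides whether the argument closes. Positivity of the charge gives the constant $1/\pi$, and the argument needs a constant below $1/2$. For large radial data, we use a new maximum principle for the distortion of the flow instead.

Several ingredients are borrowed.

- The decomposition of $f$ into cold fluids, and the use of a complex amplitude for $\psi$, follow Grenier [G1, G2].
- Hamilton–Jacobi corrections appear in [GV, HX, H]. The paper [HX] treats the kinetic and quantum models together, and [H] exploits the repulsive sign in the Riccati equation.
- The overdamped limit of our fluid is the Newtonian aggregation equation, whose convergence to a disc was proved in [BLL].

### Standard facts

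Solutions of (VP) with $C_c^1$ data are global and have compact support on bounded time intervals [UO]. Smoothness of the data persists.

Equation (SP) is globally well posed in $\{\psi\in H^1:\sqrt{\log\langle x\rangle}\,\psi\in L^2\}$ [M]. Schwartz regularity persists by the usual induction, since commuting $x^\alpha\partial^\beta$ with the potential produces only derivatives of $\phi$.

Both systems conserve mass and energy. We also use
$$\|K*h\|_\infty\le C\|h\|_1^{1/2}\|h\|_\infty^{1/2},\qquad[\nabla K*h]\le C[h],\tag{3}$$
where $[\,\cdot\,]$ is the $C^{1/2}$ seminorm. Pointwise norms of matrices are operator norms.

## 2. The blow-down and two criteria

Set
$$s=\log t,\qquad q=x/t,\qquad n(s,q)=t^2\rho(t,tq),\qquad F(s,q)=tE(t,tq)=K*n.$$
A dot denotes $d/ds$ along a trajectory. The characteristic equations become
$$\ddot q+\dot q=F(s,q),\qquad v=q+\dot q.\tag{4}$$

Let $s_1=\log t_1$, $Q=X/t$ and $J=D_yQ$. Thus $Q(s_1,y)=y$ and $\dot Q(s_1,y)=0$. While $Q(s,\cdot)$ is a diffeomorphism, define $U$ by $\dot Q=U(s,Q)$, and put $S=\nabla U$ and $\theta=\operatorname{tr}S$. Then
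$$\partial_sU+U\cdot\nabla U+U=F.\tag{5}$$
Along $Q$ we have
$$\dot J=SJ,\qquad\dot S+S+S^2=\nabla F,\qquad\dot\theta+\theta=n-\operatorname{tr}S^2.\tag{6}$$
The matrix $S$ is symmetric, because $\nabla F$ is symmetric and $S(s_1)=0$. The deviation from a cold fluid is measured by
$$\mathcal R:=\partial_sn+\operatorname{div}(nU),\qquad\text{so that}\quad\dot n=-\theta n+\mathcal R\ \text{ along }Q.\tag{7}$$

In this section constants may depend on the solution.

**Proposition 3.** *Suppose a solution of (VP) or (SP) satisfies, for large $s$,*
$$\|n(s)\|_\infty\le s^{-1}+Cs^{-4/3}.\tag{8}$$
*Then (a) holds. For (VP), so does (b), apart from its last sentence.*

*Proof.* **Second moment.** Let $I=\int|q|^2n\,dq$, and let $\mathcal K$ be $\iint|v|^2f$ or $\|\nabla\psi\|_2^2$. Expanding the nonnegative quantity $\iint|v-x/t|^2f$, or $\|(-i\nabla-x/t)\psi\|_2^2$, gives $I+\dot I\le\mathcal K$. By energy conservation and Jensen's inequality,
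$$\mathcal K=C+\frac1{2\pi}\iint\log|x-x'|\,\rho(x)\rho(x')\le C+\frac{M^2}{4\pi}\log\frac{2t^2I}{M}.$$
This gives first $I\le C(1+s)$, and then
$$I\le\frac{M^2}{2\pi}s+C\log(2+s).$$

**The disc.** Let $\eta=Cs^{-1/3}$ with $C$ large. For $\nu=\nu_t$ we have
$$0\le\nu\le1+\eta,\qquad\int\nu=M,\qquad\int|\xi|^2\nu\le\frac{M^2}{2\pi}+\eta=\int_B|\xi|^2+\eta.$$
Put $p(\xi)=|\xi|^2-M/\pi$. Then $\int p\,(\nu-\mathbf 1_B)\le\eta$. The integrand is nonnegative except on $B\cap\{\nu>1\}$, where it is at least $-\eta M/\pi$. Hence $\int|p|\,|\nu-\mathbf 1_B|\le C\eta$.

The set $\{|p|\le\sqrt\eta\}$ has area at most $2\pi\sqrt\eta$, so $\|\nu-\mathbf 1_B\|_1\le C\sqrt\eta$. This also forces $\liminf\|\nu_t\|_\infty\ge1$. By (3),
$$\sup_\xi\big|\sqrt s\,F(s,\sqrt s\,\xi)-F_B(\xi)\big|\le Cs^{-1/12},\qquad F_B(\xi):=K*\mathbf 1_B=\frac\xi2\min\Big(1,\frac M{\pi|\xi|^2}\Big).$$
Since $\max|F_B|=\sqrt{M/(4\pi)}$, this proves (a).

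**Characteristics.** By (4), $|\dot q|\le Cs^{-1/2}$ and $\dot v=F$. Hence $\omega=v/\sqrt s$ satisfies $|\omega-q/\sqrt s|\le C/s$ and
$$s\dot\omega=F_B(\omega)-\omega/2+O(s^{-1/12}).$$
Let $d=\operatorname{dist}(\omega,B)$. The vector $F_B(\omega)-\omega/2$ points toward the origin and has length between $d/2$ and $d$. Thus $s\dot d\le-d/2+Cs^{-1/12}$ almost everywhere. It follows that $d\le Cs^{-1/12}$ and $|\dot\omega|\le Cs^{-13/12}$.

So $\omega$ converges to a point $\Omega\in\overline B$, locally uniformly in the initial point. Finally, $q/\sqrt s$ pushes $f_0\,dx\,dv$ forward to $\nu_t\,d\xi$, which identifies the law of $\Omega$. ∎

**Proposition 4.** *For a solution of (VP), suppose that $Q(s,\cdot)$ is a $C^2$ diffeomorphism for all $s\ge s_1$, and that*
$$\|S(s)\|_\infty\to0,\qquad\|\nabla S(s)\|_\infty\le Ce^{s/10},\qquad\det J\ge c>0.\tag{9}$$
*Then (c) holds.*

*Proof.* By (6) and (9), $|J^{\pm1}|\le Ce^{o(s)}$ and $|\nabla_yJ|\le Ce^{s/10+o(s)}$.

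Along a characteristic put $w=e^s(\dot q-U(s,q))$. Equations (4) and (5) give
$$\dot q=U+e^{-s}w,\qquad\dot w=-Sw.\tag{10}$$
Thus $|w|\le Ce^{o(s)}$ on the support of $f$.

Let $(\delta q,\delta w)$ solve the linearization of (10) along a characteristic in the support. The quantity $\mathcal N=|\delta q|+e^{-s/9}|\delta w|$ satisfies
$$|\dot{\mathcal N}|\le\big(\tfrac19+|S|+e^{-8s/9}+Ce^{-s/9}|\nabla S||w|\big)\mathcal N=\big(\tfrac19+o(1)\big)\mathcal N.$$
Integrating backward to $s_1$ shows that, in the variables $(q,w)$,
$$|\nabla_{q,w}f|\le Ce^{s/9+o(s)}.$$

Now write $q=Q(s,y)$ and $\zeta=J^Tw$. These are the coordinates in (c). Let $G(s,y,\zeta)$ denote $f$ in these coordinates. Since $S$ is symmetric, (10) becomes
$$\dot y=e^{-s}J^{-1}w,\qquad\dot\zeta=(\dot y\cdot\nabla_yJ)^Tw.$$
Both right sides are $O(e^{-9s/10+o(s)})$ on the support. Hence $G$ is supported in a fixed compact set.

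The chain rule gives $|\nabla_{y,\zeta}G|\le Ce^{s/9+s/10+o(s)}$. Since $G$ is constant along characteristics, $|\partial_sG|\le Ce^{-s/2}$. This proves convergence to some $f_\infty\in C_c$ at the stated rate.

Consequently $(n\circ Q)\det J=\int G\,d\zeta$ converges to $n_\infty$ in $L^1\cap L^\infty$ at the rate $e^{-s/2}$. As $\det J\ge c$,
$$\|n-Q_\#n_\infty\|_{L^1\cap L^\infty}\le Ce^{-s/2}.$$
Now (3) gives (2). ∎

## 3. Small data

We begin with the scale-by-scale estimate, keeping track of the constant on the intermediate scales.

**Lemma 5.** *Suppose $0\le n\le A$, $\int n=M$ and $0<\delta\le R$. Then*
$$\|\nabla K*n\|_\infty\le\frac A\pi\log\frac R\delta+\frac A2+2[n]\,\delta^{1/2}+\frac M{2\pi R^2}.$$

*Proof.* The matrix is symmetric, so it suffices to bound its quadratic form. Let $e$ be a unit vector, and let $\vartheta$ be the angle between $y$ and $e$. Then
$$e\cdot(\nabla K*n)(q)\,e=\frac{n(q)}2-\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{\cos2\vartheta}{|y|^2}\,n(q-y)\,dy.$$
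On $|y|<\delta$, subtract $n(q)$. This region contributes at most $2[n]\delta^{1/2}$. The region $|y|>R$ contributes at most $M/(2\pi R^2)$.

On each intermediate circle, $\big|\int_0^{2\pi}\cos(2\vartheta)\,n\,d\vartheta\big|\le2A$. Indeed $0\le n\le A$, and the positive and negative parts of $\cos2\vartheta$ each have integral $2$. Integrating in the radius gives the logarithmic term. ∎

We treat case (S) and Theorem 2 together, with $s_1=0$. Let $N$ be a large absolute constant, and set
$$\sigma=s+N,\qquad\gamma=N^{-2/3},\qquad\varepsilon=N^{-3}.$$
In Steps 1–4, constants $C$ are absolute and independent of $N$. Assume that on $[0,T]$
$$\|n(s)\|_\infty\le1.02\,\sigma^{-1},\qquad\|\nabla F(s)\|_\infty\le\sigma^{-2/3}.\tag{H}$$
Both inequalities are strict at $s=0$, since $\|n(0)\|_{L^1\cap H^2}\le C\varepsilon$. We will improve both on $[0,T]$.

### Step 1. Cold flows

For $z\in\mathbb R^2$, let $Q_z(s,y)$ solve (4) with $Q_z(0)=y$ and $\dot Q_z(0)=z$. Thus $Q_0=Q$. Let $J_z=D_yQ_z$.

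The matrix $S_z=\dot J_zJ_z^{-1}$ solves the Riccati equation in (6) with $S_z(0)=0$. The function $\ell=1.01\,\sigma^{-2/3}$ satisfies $\dot\ell+\ell-\ell^2>\sigma^{-2/3}$ for large $N$. Comparison, followed by the equation for the trace $\theta_z$, gives
$$|S_z|\le\ell\le2\gamma,\qquad-C\sigma^{-4/3}\le\theta_z\le C\sigma^{-1},\qquad\det J_z\ge\tfrac12.\tag{11}$$

Since $Q_z-y$ is bounded, $Q_z(s,\cdot)$ is a proper local diffeomorphism of $\mathbb R^2$, hence a diffeomorphism. Its velocity field $U_z$ solves (5) with $U_z(0)=z$.

On $[0,T]$, every spatial derivative of $F$ of positive order is $O(\langle q\rangle^{-2})$. The variational equations give the same for $U_z$. This justifies the energy estimates below.

### Step 2. The remainder is small

We claim that
$$\|\mathcal R\|_{H^2}\le C\varepsilon e^{-s/2},\qquad\|\nabla^4S\|_2\le C\varepsilon e^{C\gamma s}.\tag{12}$$

We use Moser's inequality
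$$\|\partial^\alpha h_1\,\partial^\beta h_2\|_2\le C\big(\|h_1\|_\infty\|\nabla^4h_2\|_2+\|h_2\|_\infty\|\nabla^4h_1\|_2\big),\qquad|\alpha|+|\beta|=4.$$
Suppose $\partial_sh+V\cdot\nabla h+\mu h=\mathcal B(\nabla V,h)+\mathcal F$, where $\mu$ is a constant and $\mathcal B$ is a fixed bilinear map. Differentiating four times and integrating by parts gives
$$\Big(\frac d{ds}+\mu\Big)\|\nabla^4h\|_2\le C\|\nabla V\|_\infty\|\nabla^4h\|_2+C\|h\|_\infty\|\nabla^5V\|_2+\|\nabla^4\mathcal F\|_2.\tag{13}$$
Apply this to $h=\nabla U_z$, with $\mu=1$ and $\mathcal F=\nabla F$. For large $N$, the quantity $Y_z=\|\nabla^5U_z\|_2$ satisfies $\dot Y_z+\frac12Y_z\le C\|\nabla^4n\|_2$. Hence
$$Y_z(s)\le C\sup_{s'\le s}\|\nabla^4n(s')\|_2.\tag{14}$$

**Proof of (12) for (VP).** Let $n_z$ be the push-forward of $g_z$ by $Q_z$. Then
$$n=\int n_z\,dz,\qquad\partial_sn_z+\operatorname{div}(n_zU_z)=0.$$
By (11), $\|n_z\|_p\le2\|g_z\|_p$ for $1\le p\le\infty$. By (13),
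$$\frac d{ds}\|\nabla^4n_z\|_2\le C\gamma\|\nabla^4n_z\|_2+C\|g_z\|_\infty Y_z.$$
Let $Z(s)=\sup_{s'\le s}\int(1+|z|)\|\nabla^4n_z(s')\|_2\,dz$. Using (14),
$$Z(s)\le C\varepsilon+C(\gamma+\varepsilon)\int_0^sZ.$$
Therefore $Z+\sup_zY_z\le C\varepsilon e^{C\gamma s}$.

The function $w_z=e^s(U_z-U)$ solves
$$\partial_sw_z+U_z\cdot\nabla w_z=-Sw_z,\qquad w_z(0)=z.$$
Thus $\|w_z\|_\infty\le|z|e^{2\gamma s}$. By (13) and Moser's inequality,
$$\frac d{ds}\|\nabla^4w_z\|_2\le C\gamma\|\nabla^4w_z\|_2+C\|w_z\|_\infty(Y_z+Y_0),$$
so $\|\nabla^4w_z\|_2\le C|z|e^{C\gamma s}$. Finally,
$$\mathcal R=-e^{-s}\operatorname{div}\int n_zw_z\,dz.$$
These bounds give $\|\mathcal R\|_{H^2}\le C\varepsilon e^{-(1-C\gamma)s}$, which proves (12).

**Proof of (12) for (SP).** The action $\Theta$ solves
$$\partial_t\Theta+\tfrac12|\nabla\Theta|^2=\phi,\qquad\nabla\Theta(t,tq)=q+U(s,q).$$
Write $\psi(t,x)=t^{-1}e^{i\Theta(t,x)}a(s,x/t)$. Then
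$$\partial_sa+U\cdot\nabla a+\tfrac12\theta a=\tfrac i2e^{-s}\Delta a,\qquad n=|a|^2,\qquad\mathcal R=-e^{-s}\operatorname{Im}(\bar a\Delta a).\tag{15}$$
We have $\|a(0)\|_{H^4}\le\varepsilon$, and $\|a\|_\infty^2\le\gamma$ by (H).

The operator $i\Delta$ is skew-adjoint and commutes with derivatives, so it does not contribute to (13). Let $Z(s)=\sup_{s'\le s}\|\nabla^4a(s')\|_2$. By (14) and Moser's inequality, $Y_0\le C\sqrt\gamma\,Z$. Then (13) gives $Z(s)\le C\varepsilon+C\gamma\int_0^sZ$. Together with conservation of mass, this yields
$$\|a\|_{H^4}\le C\varepsilon e^{C\gamma s}.\tag{16}$$
Since $H^2$ is an algebra, (12) follows.

### Step 3. Improving the density bound

Along $Q$, put $h=ne^{-\theta}$. By (6) and (7),
$$\dot h=-e^\theta h^2+h\operatorname{tr}S^2+e^{-\theta}\mathcal R.$$
Use (H), (11), (12) and $\varepsilon e^{-s/2}\le C\sigma^{-3}$. They give
$$\dot h\le-h^2+C_0\sigma^{-7/3}$$
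with an absolute constant $C_0$. The function $\sigma^{-1}+2C_0\sigma^{-4/3}$ is a strict supersolution, and it exceeds $h$ at $s=0$. Hence, for large $N$,
$$\|n(s)\|_\infty\le\sigma^{-1}+C\sigma^{-4/3}\le1.01\,\sigma^{-1}.\tag{17}$$

### Step 4. Improving the field-gradient bound

Let $\Lambda(s)=\int_0^s\ell\le3.03\,\sigma^{1/3}$. By (11), the backward flow of $U$ from $s$ to $s'$ has Lipschitz constant at most $e^{\Lambda(s)-\Lambda(s')}$. Therefore a solution of $\partial_sh+U\cdot\nabla h+\mu h=\mathcal F$ satisfies
$$e^{-\Lambda(s)/2}[h(s)]\le e^{-\mu s}[h(0)]+\int_0^se^{-\mu(s-s')}e^{-\Lambda(s')/2}[\mathcal F(s')]\,ds'.$$

Let $\alpha(s)$ and $\beta(s)$ be the suprema over $[0,s]$ of $e^{-\Lambda/2}[n]$ and $e^{-\Lambda/2}[S]$, respectively. Apply the last inequality to $S$. Since $[\nabla F]\le C[n]$ and $[S^2]\le\frac12[S]$, we obtain $\beta\le C\alpha$.

Next apply it to $n$. We have $[\theta n]\le C\sigma^{-1}([n]+[S])$ and $[\mathcal R]\le C\varepsilon e^{-s/2}$, so
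$$\alpha(s)\le C\varepsilon+C\int_0^s\frac{\alpha(s')}{s'+N}\,ds'.$$
By Gronwall's inequality, $[n]\le\sigma^{C_1}e^{\Lambda/2}$ with an absolute constant $C_1$.

Now use Lemma 5 with $A=1.02/\sigma$, $R=\sqrt\sigma$ and $\delta=\sigma^{-2C_1-2}e^{-\Lambda}$. Since $M\le1$,
$$\|\nabla F\|_\infty\le\frac{1.02}{\pi\sigma}\Lambda+\frac{C\log\sigma}\sigma\le\frac{3.0906}\pi\,\sigma^{-2/3}+\frac{C\log\sigma}\sigma.$$
As $3.0906/\pi<0.984$, the right side is at most $0.99\,\sigma^{-2/3}$ for large $N$.

### Conclusion for small data

By continuity, (H) holds for all $s\ge0$, and so do (11), (12) and (17). Estimate (17) implies (8). Also, for large $N$,
$$\|\nabla S\|_\infty\le C\big(\|S\|_\infty+\|\nabla^4S\|_2\big)\le Ce^{s/10},$$
so (9) holds. Propositions 3 and 4 prove Theorem 1 in case (S).

For (SP), Proposition 3 gives (a). The profile in Theorem 2 is $\Psi=(\det J)^{1/2}\,a\circ Q$. By (15),
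$$\partial_s\Psi=\tfrac i2e^{-s}(\det J)^{1/2}(\Delta a)\circ Q.$$
By (11) and (16), this is $O(e^{-s/2})$ in $L^2\cap L^\infty$. Hence $\Psi$ converges at the stated rate. Since $|\Psi|^2=(n\circ Q)\det J$, formula (2) follows as in Proposition 4. This proves Theorem 2. ∎

## 4. Radial data of any size

Assume (R). Constants may now depend on $f_0$. Put $r=|q|$ and $m(s,r)=\int_{|q|<r}n\,dq$, so that $F=mq/(2\pi r^2)$. The angular momentum $L=x\wedge v$ is conserved along characteristics. We verify (8) and (9).

### Step 1. The enclosed charge

Along a characteristic, $x''=\beta(t)x$ for some $\beta\ge0$. The scalar $x(1)\wedge x(t)$ solves the same equation, with initial value $0$ and initial derivative $L$. Hence $|x(1)||x(t)|\ge|L|(t-1)$, a bound also found in [BMP]. By (R), there is $c>0$ such that
$$n=m=0\qquad\text{for }r\le2c,\ s\ge1.$$

By (4), $(\partial_s^2+\partial_s)|q|^2\ge m(s,|q|)/\pi$. Under the measure $f_0\,dx\,dv$, the variable $m(s,|q(s)|)$ is uniformly distributed on $[0,M]$. Its integral over any set $\mathcal A$ of particles of mass $m_0$ is therefore at least $m_0^2/2$. Integrating in time,
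$$\int_{\mathcal A}|q(s)|^2f_0\,dx\,dv\ge\frac{m_0^2}{2\pi}(s-1)-Cm_0.$$
For given $s$ and $r$, take $\mathcal A=\{|q(s)|<r\}$. This gives $m(s,r)\le2\pi(r^2+C)/(s-1)$. Since $m$ vanishes for $r\le2c$,
$$m(s,r)\le Cr^2/s\qquad(s\ge2).\tag{18}$$

### Step 2. One-dimensional cold flows

Extend $n$ and $m$ by zero to $r\le0$. Let $\chi\ge0$ be smooth on $\mathbb R$, bounded together with its derivatives, and equal to $r^{-3}$ for $r\ge c$. For $s\geq 2$, characteristics in the support satisfy
$$\ddot r+\dot r=P_L(s,r):=\frac m{2\pi r}+L^2e^{-2s}\chi(r).\tag{19}$$
By (18), for $L$ in the relevant bounded range,
$$\partial_rP_L=n-b,\qquad|b|\le C_2/s.$$
Fix $\delta=1/20$. Choose $s_1$ large, in particular so that $C_2/s_1\le\delta/4$.

For $\lambda=(z,L)$ and $y\in\mathbb R$, let $r_\lambda(s,y)$ solve (19) with $r_\lambda(s_1)=y$ and $\dot r_\lambda(s_1)=z$. We restrict $\lambda$ to a compact set containing $0$ and all values that occur on $\operatorname{supp}f(t_1)$. Put $j=\partial_yr_\lambda$ and $u=(\partial_sj)/j$. Then
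$$\dot u+u+u^2=n-b,\qquad u(s_1)=0.$$
For large $s_1$, the function $-2C_2/s$ is a strict subsolution, because $n\ge0$. Also $\dot u+u\le n+|b|$. So $u$ exists for all time, and
$$u\ge-2C_2/s\ge-\delta/2,\qquad0<1/j\le Cs^C.\tag{20}$$
Each $r_\lambda(s,\cdot)$ is thus a $C^2$ diffeomorphism of $\mathbb R$.

Let $g_\lambda(y)\ge0$ be $t_1f(t_1)$, written in the variables $(y,z,L)$. This is a $C_c^1$ function. Conservation of charge gives
$$rn(s,r)=\int\frac{g_\lambda}{j}\,d\lambda,\tag{21}$$
where the integrand is evaluated at $y=r_\lambda^{-1}(s,r)$. It follows that $n+|u|\le Cs^C$.

### Step 3. A maximum principle for the distortion

Let $k=j_y/j^2$ and $\kappa(s)=\sup_{y,\lambda}|k|$. We claim that
$$\kappa(s)\le\bar\kappa(s):=Ae^{\delta s}\tag{22}$$
for a sufficiently large constant $A$.

We have
$$\partial_r(g_\lambda/j)=g_\lambda'/j^2-k\,g_\lambda/j.\tag{23}$$
By (21) and the positivity of $g_\lambda$, this gives $|n_r|\le\kappa n+Cs^C$. Hence
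$$|\partial_r^2P_L|\le\kappa n+Cs^C.\tag{24}$$
It is essential that the coefficient of $\kappa n$ is exactly $1$.

Along a trajectory, let $\mathcal L=\partial_s^2+\partial_s-(n-b)$. Differentiating (19) in $y$ gives $\mathcal Lj=0$ and $\mathcal Lj_y=j^2\,\partial_r^2P_L$. A direct computation, using (20), gives
$$\mathcal L(\bar\kappa j^2)=\bar\kappa j^2\big(n-b+\delta+\delta^2+4\delta u+2u^2\big)\ge\bar\kappa j^2\,(n+\delta/2).$$
Choose $A$ so that $\delta\bar\kappa/2$ dominates the term $Cs^C$ in (24).

As long as $\kappa\le\bar\kappa$, the functions $W_\pm=\bar\kappa j^2\pm j_y$ satisfy $\mathcal LW_\pm\ge0$. Therefore
$$\partial_s\big(e^sj^2\,\partial_s(W_\pm/j)\big)=e^sj\,\mathcal LW_\pm\ge0.$$
At $s=s_1$, the quotient $W_\pm/j$ equals $\bar\kappa(s_1)$ and has positive derivative. So $W_\pm/j\ge\bar\kappa(s_1)$, that is,
$$|k|\le\bar\kappa(s)-\bar\kappa(s_1)/j.$$
On bounded time intervals, $j$ is bounded uniformly in $y$ and $\lambda$. The inequality $\kappa\le\bar\kappa$ has therefore been strictly improved. Since $\kappa$ is continuous and $\kappa(s_1)=0$, this proves (22).

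### Step 4. The remainder is small

Define $V_\lambda$ by $\dot r_\lambda=V_\lambda(s,r_\lambda)$, so that $u=\partial_rV_\lambda$. Along $r_\lambda$,
$$\tfrac d{ds}u_r+(1+3u)u_r=\partial_r^2P_L.$$
By (20), (22) and (24), $|u_r|\le Cs^Ce^{\delta s}$.

The difference $w=V_\lambda-V_0$ solves
$$\partial_sw+V_\lambda w_r+(1+\partial_rV_0)w=L^2e^{-2s}\chi,\qquad w(s_1)=z.$$
By (20), $|w|\le Cs^Ce^{-s}$. The interpolation inequality $\|w_r\|_\infty^2\le4\|w\|_\infty\|w_{rr}\|_\infty$ then gives $|w_r|\le Cs^Ce^{-(1-\delta)s/2}$.

The flow $Q$ of Section 2 is the radial map given by $r_0$, and $U=V_0\,q/|q|$. For $|y|\le2c$ this flow is the identity, so it is a $C^2$ diffeomorphism of the plane. By (21),
$$r\mathcal R=-\partial_r\int\frac{g_\lambda}j\,(V_\lambda-V_0)\,d\lambda.$$
The right side vanishes for $r<2c$. Using (23) and the preceding bounds, we obtain
$$\|\mathcal R\|_\infty\le Ce^{-s/3}.\tag{25}$$

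### Step 5. The sharp density bound

From now on $u=\partial_rV_0$. The eigenvalues of $S$ are $u$ and $\tau=V_0/r$. Along $Q$,
$$\dot\tau+\tau+\tau^2=\frac m{2\pi r^2},\qquad\tau(s_1)=0.$$
By (18), $0\le\tau\le C/s$.

Whenever $\theta=u+\tau\le0$, (20) gives $\operatorname{tr}S^2\le Cs^{-2}$. The last equation in (6) therefore implies $\theta\ge-Cs^{-2}$. In particular, $\det J$ is bounded below by a positive constant.

Fix a trajectory of $Q$ and a large time $T$. Let $n_T$ be the value of $n$ on this trajectory at time $T$, and put $D(s)=\det J(s)/\det J(T)$. Then $0<D\le C$ on $[s_1,T]$. By (7) and (25), $nD=n_T+O(e^{-s/3})$ there. Hence, by (6),
$$\ddot D+\dot D=(n+2u\tau)D\ge n_T-Cs^{-2}.$$
At $s=\sqrt T$ we have $\dot D+D=(1+\theta)D\ge0$. Integrating from that time,
$$\dot D+D\ge n_T(s-\sqrt T)-CT^{-1/2}.$$
A second integration gives
$$1=D(T)\ge n_T(T-\sqrt T-1)-CT^{-1/2}.$$
All constants are independent of the trajectory. Thus $\|n(T)\|_\infty\le T^{-1}+CT^{-3/2}$, which implies (8).

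Now $\dot u+u\le n+|b|\le C/s$, so $\|S\|_\infty\le C/s$. Since $U$ vanishes for $r\le2c$,
$$|\nabla S|\le C(|u_r|+|u|+\tau)\le Ce^{s/10}.$$
This verifies (9), and Propositions 3 and 4 apply.

### Step 6. Every particle escapes at the maximal rate

Consider a characteristic on which $f>0$, with radius $r(s)$ and angular momentum $L\ne0$. Let $\mathcal A$ be the set of particles whose radius $\tilde r$ and angular momentum $\tilde L$ satisfy
$$\tilde r(s_1)<r(s_1),\qquad\dot{\tilde r}(s_1)<\dot r(s_1),\qquad|\tilde L|<|L|.$$
This is an open set with the given particle in its closure. By continuity of $f$, it has mass $m_0>0$.

For a particle of $\mathcal A$ in the support of $f$, let $d=r-\tilde r$. While $d\ge0$, equation (19) and the bound $\partial_rP_L\ge-1/4$ give $\ddot d+\dot d+d/4\ge0$. In other words, $e^{s/2}d$ is convex. Its value and derivative at $s_1$ are positive, so $d>0$ for all $s\ge s_1$.

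Consequently $m(s,r(s))\ge m_0$ for $s\ge s_1$, and $(\partial_s^2+\partial_s)r^2\ge m_0/\pi$. Hence $r^2\ge m_0s/\pi-C$, so $|\Omega|^2\ge m_0/\pi>0$. This completes the proof of Theorem 1. ∎
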